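\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title[Equality of Sobolev and CLR constants]{Equality of Sobolev and CLR Constants on Manifolds and Hypersurfaces, with Arbitrary Magnetic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every complete manifold of dimension three or four with non-negative Ricci curvature and Euclidean volume growth, the sharp Cwikel--Lieb--Rozenblum constant is the one dictated by the sharp Sobolev inequality. We also prove a sharp bound on the number of bound states on arbitrary hypersurfaces of such four-manifolds. The constants are unchanged by magnetic fields, non-abelian gauge fields and matrix-valued potentials.
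\end{abstract}

\keywords{Schr\"odinger operator, CLR inequality, sharp constant, Ricci curvature, magnetic field}

\maketitle

\section{Introduction}

A Sobolev inequality $(u,Tu)\geq S\|u\|_q^2$ says that $T-V$ has no bound state unless $\int V^\kappa\geq S^\kappa$, where $\kappa=q/(q-2)$. The inequality of Cwikel \cite{Cw}, Lieb \cite{Li} and Rozenblum \cite{Ro} (CLR) says that the number of bound states is at most $L\int V^\kappa$. Building on Li and Yau \cite{LY}, Frank, Lieb and Seiringer \cite{FLS} showed for a large class of kinetic energies $T$ that the sharp constants satisfy
\begin{equation}\label{eq:fls}
S^{-\kappa}\leq L\leq e^{\kappa-1}S^{-\kappa}\,,
\end{equation}
and that the upper bound survives a magnetic field. This leaves the question whether $L=S^{-\kappa}$, that is, whether $N$ bound states cost at least $N$ times as much as one.

For $-\Delta$ on $\R^d$ the question goes back to \cite{GMGT,LT}. Glaser, Grosse and Martin \cite{GGM} showed that the answer is negative for $d\geq7$, and positive for radial potentials if $d=4$. For $d=3$ the constant in \cite{Li} is almost $1.5$ times the conjectured one. See \cite{FLS2,HKRV} for matrix-valued potentials and \cite{FGL} for a fixed number of bound states. The related problem for eigenvalue moments has recently been solved in one dimension \cite{RS,OAI}, in two dimensions for small exponents \cite{FI}, and for eigenvalue sums in high dimensions \cite{CDL}. These results do not concern the number of bound states.

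We shall show that $L=S^{-\kappa}$ in dimensions three and four, and that the reason is the sign of the Ricci curvature; neither symmetry nor flatness is needed. The three-dimensional result is a special case of an inequality on hypersurfaces. Since the bound does not see magnetic fields, it gives, for instance, the sharp CLR constant for $-(\nabla+iA)^2-a|x|^{-2}$ on $\R^3$. We make no claim about dimensions five and six, or about moments of positive order.

\section{Main results}

\subsection{The setup}
Let $Y$ be a smooth Riemannian manifold of dimension $d$ without boundary. If $Y$ is complete and connected with $\Ric\geq0$, its asymptotic volume ratio is
$$
\theta=\lim_{r\to\infty}\frac{\mathrm{Vol}\,B_r}{|\mathbb B^d|\,r^d}\in[0,1]\,,
$$
where $\mathbb B^d$ is the Euclidean unit ball. We call such a manifold \emph{admissible} if $\theta>0$.

We consider a Hermitian vector bundle of finite rank over $Y$ with a metric connection $D$, whose coefficients need only be in $L^2_{\rm loc}$. The basic case is $D=\nabla+iA$. A potential $V$ is a measurable field of non-negative endomorphisms, and $\|V\|_p^p=\int_Y\Tr V^p$. If $T$ has the quadratic form $t$, then $N(T-V)$ is the supremum of the dimensions of spaces of smooth, compactly supported sections on which $t[u]<\int\langle u,Vu\rangle$ for $u\neq0$. By the variational principle this is the number of negative eigenvalues.

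The sharp Sobolev constants of $\R^3$ and $\R^4$ are $S_3=3(\pi/2)^{4/3}$ and $S_4=8\pi/\sqrt6$. We put $L_d=S_d^{-d/2}$, so that
$$
L_3=\frac{4}{3\sqrt3\,\pi^2}\,,\qquad L_4=\frac{3}{32\pi^2}\,.
$$

\subsection{Main results}
In the first theorem the hypersurface need not be complete or embedded. Its mean curvature $H$ is the sum of the principal curvatures.

\begin{theorem}[Sharp CLR inequality on hypersurfaces]\label{hyper}
Let $M$ be an admissible four-manifold with volume ratio $\theta$, and let $\Sigma$ be an immersed hypersurface in $M$ with a unit normal field. Then for every bundle, connection and potential on $\Sigma$,
\begin{equation}\label{eq:hyper}
N\Big(D^*D+\frac{H^2}{12}-V\Big)\leq\frac{L_3}{\theta}\int_\Sigma\Tr V^{3/2}\,.
\end{equation}
\end{theorem}

\begin{theorem}[Equality of Sobolev and CLR constants]\label{main}
Let $Y$ be an admissible manifold of dimension $d=3$ or $4$. Then for every bundle, connection and potential on $Y$,
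\begin{equation}\label{eq:main}
N(D^*D-V)\leq\frac{L_d}{\theta}\int_Y\Tr V^{d/2}\,.
\end{equation}
For the Laplace--Beltrami operator of each such $Y$ the constant is sharp, and $L=S^{-d/2}$.
\end{theorem}

The last statement follows from \eqref{eq:main} and the elementary lower bound in \eqref{eq:fls}, because the sharp Sobolev constant of $Y$ is $\theta^{2/d}S_d$ \cite{BK,Br}. Constant potentials on the unit sphere in $\R^4$ show that neither $L_3$ nor $1/12$ can be decreased in \eqref{eq:hyper}.

\subsection{Magnetic fields and a Riccati equation}
Both theorems come from one existence result. A \emph{Hermitian vector field} $X$ is a vector field whose components $X_k$ in an orthonormal frame are Hermitian $N\times N$ matrices. We sum over repeated indices and write $X^2=X_kX_k$. The symbol $|\cdot|$ denotes the Hilbert--Schmidt norm, and $\{\cdot,\cdot\}$ the anticommutator.

For smooth, compactly supported sections $v_1,\dots,v_N$ let $\gamma_{ij}=\langle v_i,v_j\rangle$ be their pointwise Gram matrix. Since $D$ is metric,
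$$
0\leq\sum_{j,k}\Big|D_kv_j+\sum_iv_i(X_k)_{ij}\Big|^2=\sum_j|Dv_j|^2+\Tr X_k\nabla_k\gamma+\Tr\gamma X^2 .
$$
An integration by parts gives, for every smooth Hermitian vector field,
\begin{equation}\label{eq:dia}
\int\Tr\gamma\,(\dv X-X^2)\leq\sum_j\int|Dv_j|^2\,.
\end{equation}
This is our form of the diamagnetic inequality, and the connection enters nowhere else. To use it we need a good field $X$. We associate with $X$ the symmetric tensor
$$
P_{kl}=\tfrac12(\nabla_kX_l+\nabla_lX_k)+\tfrac12\{X_k,X_l\}-\tfrac12X^2\delta_{kl}\,.
$$
In four dimensions $P_{kk}=\dv X-X^2$. Let $\mathcal D$ be the set of non-negative $N\times N$ matrices of trace one.

\begin{theorem}[A matrix Riccati equation]\label{riccati}
Let $M$ be an admissible four-manifold and $K\subset M$ compact. For $B\in\mathcal D$ let $W_B\not\equiv0$ be a smooth function, supported in $K$, with values in the non-negative $N\times N$ matrices. Assume that $B\mapsto W_B$ is continuous in the supremum norm and that $\ran W_B(x)\subset\ran B$ for all $x$. Then there are $B\in\mathcal D$, $\lambda>0$ and a smooth Hermitian vector field $X$ on $M$ such that
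\begin{equation}\label{eq:riccati}
\dv X-X^2=\lambda W_B=:W
\end{equation}
and
\begin{equation}\label{eq:gb}
\int_{\{W\neq0\}}\big(|W|^2-|P|^2\big)\geq8\pi^2\theta N\,.
\end{equation}
Moreover, $\int_K(|X|^2+\Tr W)\leq C$, where $C$ depends only on $M$, $K$ and $N$.
\end{theorem}

\begin{remark}
Several ingredients have earlier sources. Matrix Riccati equations and completions of the square like \eqref{eq:dia} were used in one dimension by Benguria and Loss \cite{BL} and by Read and Schulz \cite{RS}. For $N=1$ on $\R^4$, $P$ is the Schouten tensor of a conformal metric and \eqref{eq:gb} reflects the Chern--Gauss--Bonnet formula. Its relation to Sobolev constants is known from Gursky's work \cite{Gu}; see \cite{Ch} for manifolds with boundary. We obtain $X$ by minimizing the quantum Fisher information \cite{BC}, and we choose $B$ by a topological argument similar to one of Bourguignon, Li and Yau \cite{BLY}. The main points are that $B$ can be chosen so that the minimizer has full rank (Subsections \ref{sec:osc} and \ref{sec:fixed}), and that the commutators in the Gauss--Bonnet formula then have a favorable sign (Subsection \ref{sec:gb}).
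\end{remark}

\section{Illustrative examples}

\subsection{Magnetic Schr\"odinger and Pauli operators}
For $Y=\R^3$ and $A\in L^2_{\rm loc}(\R^3;\R^3)$, Theorem \ref{main} gives
$$
N\big(-(\nabla+iA)^2-V\big)\leq\frac{4}{3\sqrt3\,\pi^2}\int_{\R^3}V^{3/2}\,dx\,.
$$
The constant is $0.0780\ldots$, compared with $0.1156$ in \cite{Li}. If $F=\operatorname{curl}A\in L^{3/2}$, the Zeeman term can be treated as a matrix potential. The Pauli operator with potential $-V$ therefore has at most $L_3\int\big((V+|F|)^{3/2}+(V-|F|)_+^{3/2}\big)dx$ negative eigenvalues.

\subsection{Hardy operators}
Let $d=3$ or $4$, let $0<\alpha\leq1$ and put $a=(1-\alpha^2)(d-2)^2/4$. Then
\begin{equation}\label{eq:hardy}
N\Big(-(\nabla+iA)^2-\frac{a}{|x|^2}-V\Big)\leq\frac{L_d}{\alpha^{d-1}}\int_{\R^d}V^{d/2}\,dx\,.
\end{equation}
To see this, it suffices to consider a finite-dimensional space of test functions vanishing near the origin. Let $w=\alpha|x|^{\alpha-1}$. The substitution $u=w^{(d-2)/2}v$ turns the Hardy form into the magnetic Dirichlet integral of the cone $w^2dx^2=dr^2+\alpha^2r^2g_{\mathbb S^{d-1}}$, and it preserves $\int V^{d/2}$. Rounding off the tip with a concave warping function gives an admissible manifold with $\theta=\alpha^{d-1}$. For $A=0$ the constant in \eqref{eq:hardy} is sharp, since the Sobolev constant of this operator is $\alpha^{2(d-1)/d}S_d$ \cite{Te}.

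\subsection{Minimal hypersurfaces}
If $\Sigma$ is minimal, with second fundamental form $\mathrm{II}$ and normal $\nu$, then Theorem \ref{hyper} bounds its Morse index by
$$
\frac{L_3}{\theta}\int_\Sigma\big(|\mathrm{II}|^2+\Ric(\nu,\nu)\big)^{3/2}\,.
$$
In Euclidean space a bound of this form, with a constant coming from \cite{LY}, is due to Tysk \cite{Ty}.

\subsection{Closed hypersurfaces}
Let $\Sigma$ be closed, with Laplace eigenvalues $0=E_1\leq E_2\leq\cdots$. Taking $V=H^2/12+E$ and letting $E\downarrow E_k$, we find
$$
\int_\Sigma\Big(\frac{H^2}{9}+\frac43E_k\Big)^{3/2}\geq2\pi^2\theta\,k\,.
$$
For $k=1$ this is the Willmore inequality of Agostiniani, Fogagnolo and Mazzieri \cite{AFM} in dimension four.

\section{Proofs of the main results}

We first deduce Theorems \ref{hyper} and \ref{main} from Theorem \ref{riccati}. Let $u_1,\dots,u_N$ be a basis of a space on which $t[u]<\int\langle u,Vu\rangle$, and let $\Gamma$ be its pointwise Gram matrix. For $B\in\mathcal D$ and $\lambda>0$ the function $\gamma=\lambda B\Gamma B\not\equiv0$ is the Gram matrix of the sections $v_j=\sqrt\lambda\sum_iu_iB_{ij}$. It has the same non-zero eigenvalues as $\sum_j|v_j\rangle\langle v_j|$. Hence, by H\"older's inequality for traces,
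\begin{equation}\label{eq:holder}
\sum_jt[v_j]\leq\|V\|_{d/2}\,\|\gamma\|_{d/(d-2)}\,.
\end{equation}

\subsection{Proof of Theorem \ref{main}}
For $d=3$ apply Theorem \ref{hyper} to $Y\times\{0\}\subset Y\times\R$; the product is admissible with the same $\theta$.

For $d=4$ apply Theorem \ref{riccati} to $W_B=B\Gamma B$, so that $W=\gamma$. By \eqref{eq:dia}, \eqref{eq:riccati} and \eqref{eq:holder} we have $\|\gamma\|_2^2\leq\|V\|_2\|\gamma\|_2$. Since $P_{kk}=W$, we have $|P|^2\geq\frac14|W|^2$. Thus \eqref{eq:gb} gives
$$
8\pi^2\theta N\leq\tfrac34\|\gamma\|_2^2\leq\tfrac34\|V\|_2^2\,,
$$
which is \eqref{eq:main}. \qed

\subsection{Proof of Theorem \ref{hyper}}
We spread $\Gamma$ over a thin layer around $\Sigma$. The map $\Psi(y,r)=\exp_y(r\nu(y))$ is a local diffeomorphism near $\supp\Gamma\times[-\eta_0,\eta_0]$ for some $\eta_0>0$, and has bounded multiplicity on this set. Let $K$ be the image of the set. The metric of $M$ pulls back to $dr^2+g_r$, with volume element $j(y,r)\,dy\,dr$. Put $H_r=\partial_r\log j$, so that $H_0^2=H^2$.

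Fix a smooth non-decreasing function $\psi_0$ with $\psi_0(r)=\pm\frac12$ for $\pm r\geq1$. For small $\eta>0$ let $\psi(r)=\psi_0(r/\eta)$ and
\begin{equation}\label{eq:layer}
W_B(x)=\sum_{\Psi(y,r)=x}\frac{\psi'(r)}{j(y,r)}\,B\Gamma(y)B\,.
\end{equation}
Take $B$, $\lambda$ and $X$ from Theorem \ref{riccati}. Since $\int_M\Tr W=\int_\Sigma\Tr\gamma$, its last assertion shows that $\lambda$ is bounded independently of $\eta$. Hence so are $\|\gamma\|_{C^1}$ and $\sum_jt[v_j]$. The same assertion bounds the $L^2$ norm of the pull-back of $X$. Below, $C$ does not depend on $\eta$.

At a given point write $W=\sum_aw_a$ according to \eqref{eq:layer}, let $n_a$ be the corresponding images of $\partial_r$, and put $Q=\sum_aw_a\,n_a\otimes n_a$. Since $\Tr w_aw_b\geq0$, we have $|Q|\leq|W|$. Expanding $|P-Q|^2\geq0$ we obtain
$$
|W|^2-|P|^2\leq2\sum_a\Tr w_a\big(W-P(n_a,n_a)\big)\,.
$$
Decompose the pull-back of $X$ as $X'+X_\nu\partial_r$, with $X'$ tangent to $\Sigma$. If $\dv_r$ is the divergence of $g_r$, then
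\begin{align}
\dv X&=\partial_rX_\nu+H_rX_\nu+\dv_rX'\,,\label{eq:divsplit}\\
W-P(\partial_r,\partial_r)&=\dv_rX'-\tfrac12g_r(X',X')+H_rX_\nu-\tfrac32X_\nu^2\,.\notag
\end{align}
Therefore \eqref{eq:gb} implies $8\pi^2\theta N\leq I_1+I_2$, where
\begin{align*}
I_1&=2\iint\psi'\,\Tr\gamma\big(\dv_rX'-\tfrac12g_r(X',X')\big)\,dy\,dr\,,\\
I_2&=\iint\psi'\,\Tr\gamma\big(2H_rX_\nu-3X_\nu^2\big)\,dy\,dr\,.
\end{align*}

In the layer $g_r=g_0+O(\eta)$ and $\nabla_y\log j=O(\eta)$. Hence, as matrices,
$$
\dv_rX'-\tfrac12g_r(X',X')\leq\dv_0X'-a\,g_0(X',X')+C\eta\,,\qquad a=\tfrac12-C\eta\,.
$$
We apply \eqref{eq:dia} on $\Sigma$ to $aX'(\cdot,r)$ and use $\int\psi'=1$. This gives
$$
I_1\leq4\sum_j\int_\Sigma|Dv_j|^2+C\eta\,.
$$

For $I_2$ we expand $\Tr\gamma(X_\nu-\psi\gamma-H_r/3)^2\geq0$ to get
$$
\Tr\gamma\big(2H_rX_\nu-3X_\nu^2\big)\leq3\Tr\gamma\big(\psi\gamma+H_r/3\big)^2-6\psi\Tr\gamma^2X_\nu\,.
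$$
Since $\int\psi\psi'=0$ and $\int\psi^2\psi'=\frac1{12}$, the first term on the right contributes $\frac14\|\gamma\|_3^3+\frac13\int_\Sigma H^2\Tr\gamma+O(\eta)$ to $I_2$. After an integration by parts in $r$, the second contributes
$$
-3\iint\big(\tfrac14-\psi^2\big)\Tr\gamma^2\,\partial_rX_\nu\,dy\,dr\,.
$$
By \eqref{eq:riccati}, \eqref{eq:layer} and \eqref{eq:divsplit}, $\partial_rX_\nu\geq\psi'\gamma/j-H_rX_\nu-\dv_rX'$. The last two terms contribute $O(\sqrt\eta)$, by an integration by parts in $y$ and the Schwarz inequality, because $\frac14-\psi^2$ vanishes for $|r|\geq\eta$. The first contributes $-\frac12\|\gamma\|_3^3+O(\eta)$, because $\int(\frac14-\psi^2)\psi'=\frac16$.

Adding up and using \eqref{eq:holder},
\begin{align*}
8\pi^2\theta N&\leq4\sum_jt[v_j]-\tfrac14\|\gamma\|_3^3+C\sqrt\eta\\
&\leq\max_{z\geq0}\big(4\|V\|_{3/2}\,z-\tfrac14z^3\big)+C\sqrt\eta=\frac{32}{3\sqrt3}\|V\|_{3/2}^{3/2}+C\sqrt\eta\,.
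\end{align*}
Letting $\eta\to0$ proves \eqref{eq:hyper}. \qed

\subsection{A variational problem}\label{sec:var}
The rest of the paper is devoted to Theorem \ref{riccati}.

We use the following result of Colding and Minicozzi \cite{CM}. If $o\in M$ and $b^{-2}$ is a suitable multiple of the Green's function with pole $o$, then $b/\mathrm{dist}(o,\cdot)\to1$ at infinity and
\begin{equation}\label{eq:cm}
\lim_{R\to\infty}R^{-4}\int_{\{R\leq b\leq2R\}}\Big(\big||\nabla b|^2-1\big|^2+\big|\nabla^2b^2-2g\big|^2\Big)=0\,.
\end{equation}
Moreover, $b\Delta b=3|\nabla b|^2$ away from $o$, and $|\nabla b|$ is bounded by the Cheng--Yau gradient estimate.

Composing $b^{-2}$ with a concave function, we obtain a smooth $h>0$ that equals $b^{-2}$ outside a compact set and for which $J=-\Delta h/h$ is non-negative, compactly supported and not identically zero. Put $d\mu=h^2dx$ and $\Delta_h=h^{-2}\dv(h^2\nabla\,\cdot\,)$. Fix a smooth non-increasing $F$ with $F=1$ on $[0,1]$ and $F=0$ on $[2,\infty)$, and let $f_R=F(b/R)$. Then
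$$
|\nabla f_R|\leq C/R\,,\qquad|\Delta f_R|\leq C/R^2\,,\qquad\int|\nabla f_R|^2d\mu\to0\,.
$$
This yields a \emph{maximum principle}: if $v$ is smooth, $\int|\nabla v|^2d\mu<\infty$ and $\Delta_hv\geq0$ outside a compact set $K'\neq\emptyset$, then $v\leq\max_{K'}v$. Indeed, for $c>\max_{K'}v$, testing with $f_R\min((v-c)_+,1)$ shows that $\min((v-c)_+,1)$ is constant.

For a matrix $\rho\geq0$ and Hermitian matrices $p=(p_k)$ let
$$
i(\rho,p)=\sup_{Z_k=Z_k^*}\big(-\Tr Z_kp_k-\Tr\rho Z^2\big)=\sum_{k,a,b}\frac{|(p_k)_{ab}|^2}{2(\rho_a+\rho_b)}\,.
$$
The second expression is written in an eigenbasis of $\rho$, with $0/0=0$. The function $i$ is convex, lower semi-continuous and homogeneous of degree one. Both $|p|^2$ and $|\Tr p|^2$ are at most $4\,i(\rho,p)\Tr\rho$. If $i(\rho,p)<\infty$, then $(Z_k)_{ab}=-(p_k)_{ab}/(\rho_a+\rho_b)$ is a maximizer, which is unique if $\rho>0$.

For a function $\rho\geq0$ in $W^{1,1}_{\rm loc}$ we denote this maximizer for $p=\nabla\rho$ by $Z$, and put
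$$
s=\Tr\rho\,,\qquad X=Z-\nabla\log h\,.
$$
Thus
\begin{equation}\label{eq:sld}
\nabla_k\rho=-\{Z_k,\rho\}\,,\qquad\nabla_k(h^2\rho)=-\{X_k,h^2\rho\}\,.
\end{equation}

Fix $0\leq\omega\in C_c^\infty(M)$ with $\int\omega\,d\mu=1$, and a small geodesic ball $B_{r_0}=B_{r_0}(x_0)$ disjoint from $K\cup\supp\omega$. Let $\Omega$ be a smooth, bounded, connected open set containing this ball and $K'=K\cup\supp\omega\cup\supp J$. For $0<\varepsilon\leq1$ we minimize the convex functional
\begin{gather*}
\mathcal F[\rho]=\mathcal E[\rho]-\log\int\Tr W_B\rho\,d\mu-\varepsilon\int\omega\log\det\rho\,d\mu\,,\\
\mathcal E[\rho]=\int\big(i(\rho,\nabla\rho)+Js\big)\,d\mu\,,
\end{gather*}
with no condition at infinity.

\begin{lemma}\label{minimizer}
There is a unique minimizer $\rho$, and it depends continuously on $B$ in $L^1_{\rm loc}$. It is smooth, and $\rho$ and $\rho^{-1}$ are bounded. With $\lambda^{-1}=\int\Tr W_B\rho\,d\mu$ one has
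\begin{gather}
\dv X-X^2=\lambda W_B+\varepsilon\omega\rho^{-1}\,,\label{eq:el}\\
\mathcal E[\rho]=1+\varepsilon N\,,\qquad\int\big(|Z|^2+\lambda\Tr W_B\big)d\mu\leq N\int J\,d\mu\,.\label{eq:apriori}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Existence.} We have $\mathcal E[\rho]\geq\int(|\nabla\sqrt s|^2+Js)\,d\mu$. By the Poincar\'e and Sobolev inequalities, $\mathcal E$ controls $s$ in $L^2_{\rm loc}$, and hence $\rho$ in $W^{1,4/3}_{\rm loc}$. The logarithmic terms are bounded from below by $-C\log(2+\mathcal E[\rho])$, and $\mathcal F$ is finite at the identity matrix. A minimizer exists by lower semi-continuity. Varying $\rho$ by a constant factor gives $\mathcal E[\rho]=1+\varepsilon N$.

\emph{Positivity.} As $a\downarrow0$, the quotient $a^{-1}(i(\rho,\nabla\rho)-i(\rho+a,\nabla\rho))$ increases to $|Z|^2$. Comparing $\rho$ with $\rho+a$ therefore proves the inequality in \eqref{eq:apriori}. By \eqref{eq:sld}, $|\nabla\log\det(\rho+a)|\leq2\sqrt N|Z|$ for all $a>0$. Since $\int\omega\log\det\rho\,d\mu$ is finite, Poincar\'e's inequality shows that
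$$
\phi:=-\tfrac12\log\det\rho\in H^1_{\rm loc}\,,\qquad\nabla\phi=\Tr Z\,.
$$
In particular $\rho>0$ almost everywhere.

\emph{The equation.} Let $0\leq f\in C_c^\infty(M)$; recall that $|\nabla f|^2/f$ is bounded. The variations $\rho+af$ with $a\downarrow0$ and $(1+af)^2\rho$ with $a\to0$ give, in the sense of distributions,
\begin{equation}\label{eq:sub}
\Delta_h\phi\geq|Z|^2-NJ\,,\qquad\Delta_hs\geq-2\lambda\Tr W_B\rho-2\varepsilon N\omega\,.
\end{equation}
Subsolutions are locally bounded from above, so $\rho$ and $\rho^{-1}$ are locally bounded and $\rho\in H^1_{\rm loc}$. All smooth, compactly supported variations are now allowed, and they give
$$
h^{-2}\dv(h^2Z)-Z^2=U:=\lambda W_B+\varepsilon\omega\rho^{-1}-J\,.
$$
This is \eqref{eq:el}. Together with \eqref{eq:sld} it implies
\begin{equation}\label{eq:system}
\Delta_h\rho=2Z_k\rho Z_k-\{U,\rho\}\,,\qquad\Delta_h\phi=|Z|^2+\Tr U\,.
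\end{equation}

\emph{Regularity.} By \eqref{eq:system}, the functions $\phi$ and $\langle\xi,\rho\xi\rangle$, $\xi\in\mathbb C^N$, are locally sums of a bounded $\Delta_h$-subharmonic function and a smooth one. So they have upper semi-continuous representatives for which every point is a Lebesgue point. By polarization this defines $\rho$ everywhere, and $\phi=-\frac12\log\det\rho$ everywhere. If $x_n\to x$ and $\rho(x_n)\to\rho'$, then $\rho'\leq\rho(x)$ and $\det\rho'\geq\det\rho(x)$, so $\rho'=\rho(x)$. Thus $\rho$ is continuous.

The right side of the first equation in \eqref{eq:system} is a quadratic polynomial in $\nabla\rho$, with coefficients smooth in $(x,\rho)$. Continuous $H^1_{\rm loc}$ solutions of such systems are smooth \cite[Ch.~8]{LU}. Outside $K'$ we have $\Delta_h\phi\geq0$ and $\Delta_hs=2i(\rho,\nabla\rho)\geq2|\nabla\sqrt s|^2$, hence $\Delta_h\sqrt s\geq0$. By the maximum principle,
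\begin{equation}\label{eq:mp}
\sup_M\phi=\max_{K'}\phi\,,\qquad\sup_Ms=\max_{K'}s\,,
\end{equation}
so $\rho$ and $\rho^{-1}$ are bounded.

\emph{Uniqueness.} On the segment between two minimizers each term of $\mathcal F$ is affine. By strict concavity of $\log\det$, they agree where $\omega>0$. Since $i$ is affine on the segment, they have the same $Z$. They thus solve the same linear equation \eqref{eq:sld} along curves, and agree everywhere. Finally, if $B_n\to B$, the minimizers are precompact in $L^1_{\rm loc}$, and every limit is a minimizer for $B$ by lower semi-continuity. This proves the continuous dependence.
\end{proof}

\subsection{An oscillation estimate}\label{sec:osc}
The next lemma prevents $\rho/\Tr\rho$ from varying on small scales. Its constant does not depend on any lower bound for $\rho$.

\begin{lemma}\label{osc}
Let $\rho>0$ be smooth on $B_{r_0}$, with $\nabla_k\rho=-\{X_k,\rho\}$ and $\dv X=X^2$. Then $\sigma=\rho/\Tr\rho$ satisfies
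$$
\int_{B_r}|\nabla\sigma|^4\leq\frac{C}{\log(r_0/2r)}\qquad\text{for }r\leq r_0/6\,,
$$
where $C$ depends only on $N$ and $B_{r_0}$.
\end{lemma}

\begin{proof}
At each point we use the real inner product $(Y,Y')=\operatorname{Re}\Tr\sigma YY'$ on Hermitian matrices, with norm $\|\cdot\|$. Put $s=\Tr\rho$ and
$$
m_k=(1,X_k)\,,\quad E=(X_k,X_k)\,,\quad\tau=E-|m|^2\,,\quad\beta_l=(X_k,\nabla_kX_l)\,.
$$
Then $m=-\frac12\nabla\log s$ and $\nabla_k\sigma=-\{X_k-m_k,\sigma\}$. Consequently
\begin{equation}\label{eq:m}
|\nabla\sigma|^2\leq4\tau\,,\qquad\dv m=|m|^2-\tau\,.
\end{equation}

We take the divergence of $2s\beta_l=-\Tr(\nabla_k\rho\,\nabla_kX_l)$ and insert
$$
\nabla_l\nabla_k\rho=-\{\nabla_kX_l,\rho\}-\{X_l,\nabla_k\rho\}\,,\qquad\nabla_l\nabla_kX_l=\{X_l,\nabla_kX_l\}+\Ric_{kl}X_l\,.
$$
The terms $\Tr(\nabla_k\rho\,\{X_l,\nabla_kX_l\})$ cancel, and we get the Bochner formula
\begin{equation}\label{eq:bochner}
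\dv(s\beta)=s\|\nabla X\|^2+s\Ric_{kl}(X_k,X_l)\geq s\|\nabla X\|^2\,.
\end{equation}
Thus $\dv\beta\geq\|\nabla X\|^2+2m\cdot\beta$. Let
$$
\Xi_{kl}=\nabla_kX_l+m_lX_k-\tfrac14(E+|m|^2)\delta_{kl}\,,
$$
so that $(1,\Xi_{kk})=0$. Completing the square and using \eqref{eq:m}, we find
\begin{gather*}
\dv\beta\geq\|\Xi\|^2+\tfrac14(E+|m|^2)^2-|m|^2E=\|\Xi\|^2+\tfrac14\tau^2\,,\\
\beta_l=(X_k,\Xi_{kl})-\tfrac12m_l\dv m-\tfrac54\tau m_l\,.
\end{gather*}
We integrate against $f=\chi^2$, $\chi\in C_c^\infty(B_{r_0})$, and absorb the terms containing $\Xi$ and $\tau$ by the Schwarz inequality. Since $m$ is a gradient, $\int(m\cdot\nabla f)\dv m=\int(\frac12|m|^2\Delta f-\nabla^2f(m,m))$. Therefore
\begin{equation}\label{eq:cacc}
\frac18\int\chi^2\tau^2\leq C\int|\nabla\chi|^2E+\frac12\int\Big(\frac12|m|^2\Delta f-\nabla^2f(m,m)\Big)\,.
\end{equation}

Let $\delta=\mathrm{dist}(x_0,\cdot)$ and $\Lambda=\log(r_0/2r)$. Choose $\chi$ as a non-increasing function of $\log\delta$, equal to $1$ for $\delta\leq r$ and to $0$ for $\delta\geq r_0/2$, with $|\chi'|\leq C/\Lambda$ and $|\chi''|\leq C/\Lambda^2$. Here primes denote derivatives in $\log\delta$. Since $\nabla^2\log\delta=\delta^{-2}(g-2\nabla\delta\otimes\nabla\delta)+O(1)$, the last integrand in \eqref{eq:cacc} equals
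$$
\delta^{-2}\Big(f''\big(\tfrac12|m|^2-(m\cdot\nabla\delta)^2\big)+2f'\,(m\cdot\nabla\delta)^2\Big)+O\big(|f'|\,|m|^2\big)\,.
$$
The term with $2f'$ is non-positive. Using $|m|^2\leq E\leq|X|^2$ we conclude that
$$
\int_{B_r}\tau^2\leq\frac C{\Lambda^2}\int_{\{r<\delta<r_0/2\}}\frac{|X|^2}{\delta^2}+\frac C\Lambda\int_{B_{r_0/2}}|X|^2\,.
$$
Testing $\dv\Tr X=|X|^2$ with $\zeta^2$ gives $\int\zeta^2|X|^2\leq4N\int|\nabla\zeta|^2$. Hence $\int_{B_a}|X|^2\leq Ca^2$ for $a\leq r_0/2$. Summing over dyadic shells, we see that the right side above is at most $C/\Lambda$. The lemma follows from \eqref{eq:m}.
\end{proof}

\subsection{The choice of $B$}\label{sec:fixed}
Let $\rho$ be the minimizer of Lemma \ref{minimizer} and $\sigma=\rho/s$. In this subsection the constants $c,C>0$ are independent of $B$ and $\varepsilon$.

Lemma \ref{osc} applies to $h^2\rho$, by \eqref{eq:sld} and \eqref{eq:el}. In four dimensions the mean oscillation of $\sigma$ on $B_r$ is at most $C\|\nabla\sigma\|_{L^4(B_r)}$, with $C$ independent of $r$. We can therefore fix $r$, independently of $B$ and $\varepsilon$, such that
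\begin{equation}\label{eq:mean}
\frac1{|B_r|}\int_{B_r}|\sigma-G(B)|\leq\frac1{4N}\,,\qquad\text{where}\quad G(B):=\frac1{|B_r|}\int_{B_r}\sigma\,.
\end{equation}
For each $\varepsilon$ the map $G:\mathcal D\to\mathcal D$ is continuous.

By \eqref{eq:apriori} we have $\int_\Omega s\leq C$ and $\lambda\leq C$, and the latter implies $\int_Ks\geq c$. By \eqref{eq:sub} and \eqref{eq:mp}, $s\leq C$ on $M$. Hence $c\leq s\leq C$ on a subset of $K$ of measure at least $c$. Since $|\nabla\log s|\leq2|Z|$, Poincar\'e's inequality gives
\begin{equation}\label{eq:logs}
\|\log s\|_{L^2(\Omega)}\leq C\,.
\end{equation}

Suppose that $B$ is singular, and let $\Pi$ be the projection onto its kernel. Then $\Pi W_B=0$, so $\mathcal F$ is invariant under conjugation by $1-2\Pi$. By uniqueness, $\rho$ commutes with $\Pi$. Varying the block $\Pi\rho$ by a constant factor gives $\mathcal E[\Pi\rho]=\varepsilon\Tr\Pi$, and hence $\int_\Omega\Tr\Pi\rho\leq C\varepsilon$. Splitting $B_r$ according to whether $s\geq\sqrt\varepsilon$, and using \eqref{eq:logs}, we obtain
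\begin{equation}\label{eq:face}
\Tr\Pi G(B)\leq C\sqrt\varepsilon+C|\log\varepsilon|^{-2}<1/N
\end{equation}
for all sufficiently small $\varepsilon$, uniformly in singular $B$.

For such $\varepsilon$ there is a $B$ with $G(B)=N^{-1}I$. This is trivial if $N=1$. If it were false for some $N\geq2$, we could send $B$ to the point where the ray from $G(B)$ through $N^{-1}I$ leaves $\mathcal D$. By Brouwer's theorem this continuous map has a fixed point $B$. That point is singular and satisfies $N^{-1}I=aG(B)+(1-a)B$ for some $0<a<1$. Multiplying by $\Pi$ and taking the trace contradicts \eqref{eq:face}.

For this $B=B_\varepsilon$, \eqref{eq:mean} shows that $\sigma\geq1/(2N)$ on at least half of $B_r$. Since $|\nabla\log\det\sigma|\leq C|Z|$, Poincar\'e's inequality bounds $\log\det\sigma$ in $L^2(\Omega)$. By \eqref{eq:logs} the same holds for $\phi$. Now \eqref{eq:sub} and \eqref{eq:mp} give $\phi\leq C$ on $M$. Together with $s\leq C$ this means that
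\begin{equation}\label{eq:twosided}
c\leq\rho\leq C\quad\text{on }M\,,
\end{equation}
uniformly in $\varepsilon$.

Along a sequence $\varepsilon\to0$, the matrices $B_\varepsilon$ converge to some $B$, and the minimizers converge weakly in $H^1_{\rm loc}$ to some $\rho$ satisfying \eqref{eq:twosided}. By lower semi-continuity, $\rho$ minimizes the functional with $\varepsilon=0$ among uniformly positive functions. The proofs of \eqref{eq:el}, \eqref{eq:apriori}, \eqref{eq:system} and of smoothness apply to it without change. This proves \eqref{eq:riccati} and the last assertion of Theorem \ref{riccati}.

\subsection{End of the proof of Theorem \ref{riccati}}\label{sec:gb}
It remains to prove \eqref{eq:gb}. Put
$$
C_{kl}=\nabla_kX_l-\nabla_lX_k\,,\qquad S_{kl}=\tfrac12(\nabla_kX_l+\nabla_lX_k)\,,\qquad Q_{kl}=\tfrac12\{X_k,X_l\}\,.
$$
Expanding the squares gives
$$
|W|^2-|P|^2=\big(|\dv X|^2-|S|^2\big)-\Tr\big(X^2\dv X+2S_{kl}Q_{kl}\big)+\big(|X^2|^2-|Q|^2\big)\,.
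$$
The three terms are computed from
\begin{align*}
|\dv X|^2-|S|^2&=\nabla_l\Tr\big(X_l\dv X-X_k\nabla_kX_l\big)+\Ric_{kl}\Tr X_kX_l-\tfrac14\sum_{k,l}|C_{kl}|^2,\\
\Tr\big(X^2\dv X+2S_{kl}Q_{kl}\big)&=\nabla_l\Tr X_lX^2\,,\\
|X^2|^2-|Q|^2&=\tfrac14\sum_{k,l}\big|[X_k,X_l]\big|^2\,.
\end{align*}
The Hessian of $h^2\rho$ is symmetric, so \eqref{eq:sld} implies $\{C_{kl},\rho\}=[[X_k,X_l],\rho]$. In an eigenbasis of $\rho$ this reads
$$
(C_{kl})_{ab}=\frac{\rho_b-\rho_a}{\rho_a+\rho_b}\,[X_k,X_l]_{ab}\,.
$$
Here we use that $\rho$ has full rank. Hence $|C_{kl}|\leq|[X_k,X_l]|$. Since $\Ric\geq0$, we arrive at
$$
|W|^2-|P|^2\geq\nabla_l\Tr\big(X_lW-X_k\nabla_kX_l\big)\,.
$$

We multiply by $f_R$, with $R$ so large that $f_R=1$ near $K'$, and integrate by parts twice. The left side is non-positive where $W=0$, and $\dv X=X^2$ on $\mathcal A_R=\{R\leq b\leq2R\}$. Thus
\begin{equation}\label{eq:flux}
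\int_{\{W\neq0\}}\big(|W|^2-|P|^2\big)\geq-\int_{\mathcal A_R}\Tr\big(X^2X_l\,\nabla_lf_R+X_kX_l\,\nabla_k\nabla_lf_R\big)\,.
\end{equation}
We shall show that the right side tends to $8\pi^2\theta N$ as $R\to\infty$.

On $\mathcal A_R$ we have $X=2\nabla b/b+Z$. Testing the second equation in \eqref{eq:system} with $f_R/h$ gives
$$
\int f_R\,h\,\big(|Z|^2+\Tr U\big)\,dx=\int\phi\,\big(h\Delta f_R-f_R\Delta h\big)\,dx\,.
$$
The right side is bounded in $R$ by \eqref{eq:twosided}. Hence $\int h|Z|^2dx<\infty$, and so
\begin{equation}\label{eq:l2}
\int_{\mathcal A_R}|Z|^2=o(R^2)\,,\qquad\int_{\mathcal A_R}|X|^2=O(R^2)\,.
\end{equation}

Next, \eqref{eq:bochner} holds for $h^2\rho$ outside $K$. Since $|\beta|\leq\sqrt E\,\|\nabla X\|$, it implies
$$
\int\zeta^2h^2s\,\|\nabla X\|^2\leq4\int|\nabla\zeta|^2h^2s\,E
$$
for cut-off functions $\zeta$ supported there. By \eqref{eq:twosided}, $h^2s$ is comparable to $R^{-4}$ on $\{R/2\leq b\leq4R\}$, and $\|\nabla X\|^2\geq\frac14\|X^2\|^2\geq c|X|^4$. With \eqref{eq:l2} this gives $\int_{\mathcal A_R}|X|^4=O(1)$. Then also $\int_{\mathcal A_R}|Z|^4=O(1)$, and $\int_{\mathcal A_R}|Z|^3=o(R)$ by the Schwarz inequality.

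Finally, with $F'$ and $F''$ evaluated at $b/R$,
$$
\nabla^2f_R=\frac{F''}{R^2}\,\nabla b\otimes\nabla b+\frac{F'}{Rb}\,\big(g-\nabla b\otimes\nabla b\big)+\frac{F'}{2Rb}\,\big(\nabla^2b^2-2g\big)\,.
$$
By \eqref{eq:cm} the last term tends to zero in $L^2(\mathcal A_R)$, so it does not contribute to the limit in \eqref{eq:flux}. The other two terms are $O(R^{-2})$, and $\nabla f_R=O(R^{-1})$. By our bounds on $Z$ we may therefore replace $X$ by $2\nabla b/b$. By \eqref{eq:cm} we may then replace $|\nabla b|$ by $1$. Since $\mathrm{Vol}\{b\leq r\}\sim\theta\pi^2r^4/2$, the right side of \eqref{eq:flux} converges to
$$
-2\pi^2\theta N\int_1^2\big(8F'(x)+4xF''(x)\big)\,dx=8\pi^2\theta N\,.
$$
This proves \eqref{eq:gb} and completes the proof of Theorem \ref{riccati}. \qed

\end{document}
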